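\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\pf{{\rm perf}}
\DeclareMathOperator{\pr}{proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Algebraic polygons and flag varieties]{Algebraic polygons in positive characteristic: a characterization of flag varieties up to Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
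We prove that, over an algebraically closed field of positive characteristic, the only algebraic generalized polygons are the projective plane, the symplectic quadrangle, the split Cayley hexagon and their duals. The geometric operations are allowed to be inseparable. This is deduced from a statement valid in every rank: a projective variety which is connected by chains of fibers of morphisms that become $\P^1$-fibrations after perfection is universally homeomorphic to a complete flag variety $G/B$.
\end{abstract}

\maketitle

\section{Introduction}

Generalized polygons are the spherical buildings of rank two. Concretely, for $m\geq 3$, a generalized $m$-gon is a bipartite graph of diameter $m$ and girth $2m$; its vertices are called points and lines, and its edges flags. Whereas thick irreducible spherical buildings of higher rank were classified by Tits \cite{Ti}, polygons admit free constructions, and some further structure is needed to single out those that come from algebraic groups.

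A natural requirement is that the polygon be itself an object of algebraic geometry. Let $k$ be an algebraically closed field. Given two vertices $a,b$ at distance $m-1$, denote by $\pr_a(b)$ the neighbor of $a$ which is closest to $b$; in a projective plane this is the operation of joining two points or intersecting two lines. We call a polygon {\it algebraic} if every vertex has infinitely many neighbors, the sets $\cP$ of points and $\cL$ of lines are algebraic sets over $k$, the pairs at distance $m-1$ form a locally closed subset, and $\pr$ is a morphism on this subset, possibly after composition with a power of Frobenius. If no Frobenius is needed, the polygon is {\it separable}. The basic examples are the buildings of the simple groups of types ${\rm A}_2$, ${\rm C}_2$ and ${\rm G}_2$: the plane $\P^2(k)$, the symplectic quadrangle ${\rm W}(k)$ and the split Cayley hexagon ${\rm H}(k)$.

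\begin{problem}\label{prob}
Are these, up to duality, the only algebraic polygons?
\end{problem}

In characteristic zero the answer is affirmative, by a theorem of Kramer and Tent \cite{KT}. There one has at hand the topology of complex varieties, with Knarr's restrictions on compact connected polygons \cite{Kn} and Kramer's classification of holomorphic polygons \cite{Kr}. The results known to us that apply in positive characteristic need additional hypotheses, on the automorphisms \cite{KTV} or on the point rows and their projectivities \cite{Te1}. A good theory of dimension is not enough, since there are $m$-gons of finite Morley rank for every $m$ \cite{Te2}. In this paper we settle the case of positive characteristic.

\begin{theorem}\label{thm:polygons}
Let $k$ have characteristic $p>0$. Every algebraic polygon over $k$ is isomorphic to the building of a simple algebraic group $G$ of rank two; in particular $m\in\{3,4,6\}$. The isomorphism identifies the perfections of $\cP$ and $\cL$ with those of the quotients of $G$ by its two standard maximal parabolic subgroups. If the polygon is separable, it is an isomorphism of varieties.
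\end{theorem}

The flags of such a polygon turn out to form a variety with two fibrations by rational curves. Complex Fano manifolds with as many smooth $\P^1$-fibrations as their Picard number were shown to be complete flag manifolds by Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{OSWW}. The Fano assumption was removed in \cite[Theorem~A.1]{OSW}, and Grojnowski and Shepherd-Barron \cite{GSB} extended the result to smooth $\P^1$-fibrations over an arbitrary base.

In characteristic $p$, however, smoothness is a serious restriction. It fails for the projective plane with incidence relation $\sum x_iy_i^p=0$, and in general for quotients of semisimple groups by nonreduced parabolic subgroups \cite{We,HL}. We only assume that each morphism, separately, has the same perfection as a smooth $\P^1$-fibration; we then call it a {\it $\P^1$-fibration up to Frobenius} (see Definition \ref{def:fib}).

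\begin{theorem}\label{thm:main}
Let $X$ be a projective variety over an algebraically closed field of characteristic $p>0$, and let $\pi_i:X\to X_i$, $i=1,\dots,n$, be $\P^1$-fibrations up to Frobenius onto projective varieties, no two of them with the same fibers. Assume that any two points of $X$ are joined by a chain of fibers, or that $X$ has Picard number $n$. Then there are a semisimple group $G$ of rank $n$ and a finite bijective morphism $G/B\to X$, taking the fibers of the $n$ elementary contractions of $G/B$ to the fibers of the $\pi_i$.
\end{theorem}

The converse is clear, and the variety $X$ itself need not be homogeneous (Remark \ref{rem:example}).

The proof goes as follows. In Section \ref{sec:weyl} we attach to $X$ a Weyl group and a homogeneous model. The reflections we use, and the idea of bounding their number by an anti-invariant polynomial, are taken from \cite[Section~2]{OSWW}. In that paper $X$ is then compared with its model by showing that the extensions defining suitable Bott--Samelson varieties lie in spaces of dimension at most one. This is not available to us: we are not given a variety on which all the fibrations become smooth at once, and on the perfection of $\P^1$ the space $H^1(\cO(-2))$ is already infinite dimensional.

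We show instead that the universal cover of $X$ is a building. The general tools are collected in Section \ref{sec:BS}. Section \ref{sec:two} deals with the case $n=2$, where we must exclude wildly ramified coverings and show that certain polynomials with fractional exponents are linear forms. Theorems of Schroth and Ronan then identify the building. The general case follows in Section \ref{sec:general} from Tits' extension theorem. Theorem \ref{thm:polygons} is proved in Section \ref{sec:polygons}, and Section \ref{sec:cons} contains applications to buildings of higher rank and to wild conic bundles.

\begin{notation}
From now on $k$ has characteristic $p>0$. An algebraic set is a reduced separated $k$-scheme of finite type, and a variety is an irreducible one. Points are $k$-points. We write $N^1(X)$ for the real vector space of numerical classes of line bundles on $X$. We refer to \cite{Ro2} for buildings and to \cite{VM} for polygons.
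\end{notation}

\section{The Weyl group and the homogeneous model}\label{sec:weyl}

\subsection{Perfect varieties}

The perfection $X^\pf$ of a scheme is its inverse limit under Frobenius. A {\it perfect variety} is the perfection of a variety, and similarly for algebraic sets. Words such as projective, proper or finite refer to the objects of finite type. We will use the following standard facts (see \cite[Section~3]{BS}).
\begin{itemize}
\item[(P1)] Perfection changes neither the Zariski nor the \'etale topology, and it preserves and reflects affineness. Morphisms and vector bundles descend to a finite stage of the limit, and $\Pic(X^\pf)=\Pic(X)[1/p]$.
\item[(P2)] A proper bijective morphism of perfect algebraic sets is an isomorphism. Hence a map with closed graph and complete target is a morphism.
\item[(P3)] A dominant generically finite morphism of perfect varieties is finite \'etale over a dense open set. It is birational if its general fiber is one point.
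\end{itemize}
Intersection numbers on a projective perfect variety are computed at a finite stage. They are well defined up to a common positive factor.

Every automorphism of $(\P^1)^\pf$ is the composition of a M\"obius transformation and a map $t\mapsto t^{p^e}$, $e\in\Z$. The {\it exponent} $e$ can be read from the degree of the pull-back of $\cO(1)$, so it is constant in connected families.

\begin{definition}\label{def:fib}
A morphism of perfect varieties $\pi:X\to Y$ is a {\it $\P^1$-fibration} if $X$ is the perfection of a $Y$-scheme $S$ which is \'etale locally isomorphic to $\P^1_Y$. We call $S$ a {\it model} of $\pi$. A morphism of varieties is a {\it $\P^1$-fibration up to Frobenius} if its perfection is a $\P^1$-fibration.
\end{definition}

A model determines a relative canonical bundle $K$, and a degree $D\cdot\Gamma\in\Z[1/p]$ of every line bundle $D$ on a fiber $\Gamma$, with $K\cdot\Gamma=-2$. An isomorphism between two fibers is called {\it M\"obius} if it comes from the models. Since the Frobenius of $Y$ is invertible, $S$ can be replaced by its $e$-th Frobenius twist over $Y$, for any $e\in\Z$. This multiplies $K$ by $p^e$ and the degrees on $\Gamma$ by $p^{-e}$.

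\begin{lemma}\label{lem:loctriv}
A morphism of perfect varieties which is Zariski locally trivial, with fiber $(\P^1)^\pf$, is a $\P^1$-fibration.
\end{lemma}

\begin{proof}
The base is irreducible, so any two charts overlap, and the transition between them has constant exponent. Fix one chart, and compose each of the others with a power of Frobenius so that its transition to the fixed one has exponent zero. All the transitions are then M\"obius on every fiber. They are determined by the images of three sections, hence are given by morphisms to ${\rm PGL}_2$.
\end{proof}

\begin{notation}\label{not:X}
Until the end of Section \ref{ssec:ext}, $X$ is a projective perfect variety, and $\pi_i:X\to X_i$, $i\in I=\{1,\dots,n\}$, are $\P^1$-fibrations onto projective perfect varieties, no two with the same fibers. We choose a model of each $\pi_i$, and denote by $\Gamma_i$ a fiber and by $\alpha_i$ the relative anticanonical class.
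\end{notation}

Note that $\pi_j$ does not contract $\Gamma_i$ for $i\neq j$. In particular the numerical classes of $\Gamma_i$ and $\Gamma_j$ are not proportional.

\subsection{Reflections}

Let $W$ be the group generated by the following reflections of $N^1(X)$:
$$r_i(D)=D-(D\cdot\Gamma_i)\alpha_i.$$
For $Q\in\Sym N^1(X)$ we set $\partial_iQ=(Q-r_iQ)/\alpha_i$.

\begin{lemma}\label{lem:push}
Let $i\in I$ and $d=\dim X$.
\begin{enumerate}
\item We have $(r_iD)^d=-D^d$ for every $D\in N^1(X)$.
\item Let $T\to X$ be a morphism from a projective perfect variety, and map $T'=T\times_{X_i}X$ to $X$ by the second projection. If $Q$ is homogeneous of degree $\dim T'$, then $\int_{T'}Q=\int_T\partial_iQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $r_i$-invariant polynomial is a polynomial in $\alpha_i^2$ and in classes of degree zero on $\Gamma_i$. The latter are pulled back from $X_i$. Let $E$ be the direct image of the relative anticanonical bundle of the model. The order of vanishing filters $\pi_i^*E$ with quotients $\alpha_i,0,-\alpha_i$, so that $\alpha_i^2=-\pi_i^*c_2(E)$. Thus every invariant polynomial is numerically a polynomial in Chern classes pulled back from $X_i$.

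Applied to $D^d+(r_iD)^d$, this gives (1). For (2), write $Q=Q_0+\alpha_iQ_1$ with $Q_0,Q_1$ invariant. On $T'$ both $Q_0$ and $Q_1$ are pulled back from $T$. Hence $\int_{T'}Q=2\int_TQ_1$, and $2Q_1=\partial_iQ$.
\end{proof}

\begin{proposition}\label{prop:cartan}
The classes $\alpha_i$ are linearly independent, and so are the $\Gamma_i$. The models can be chosen so that $(\alpha_i\cdot\Gamma_j)$ is the Cartan matrix of a semisimple group. Its Weyl group is $W$, with simple reflections $r_i$.
\end{proposition}

\begin{proof}
We may assume $n\geq 2$, so that $d\geq 2$. By Lemma \ref{lem:push}, the nonzero polynomial $D\mapsto D^d$ vanishes on the mirror of every conjugate in $W$ of an $r_i$. So there are finitely many such mirrors.

If two of these reflections have the same mirror $\{\lambda=0\}$, their product has the form $D\mapsto D+\lambda(D)E$, and it preserves $D^d$. For $H$ ample we have $\lambda(H)\neq 0$, so $(H+sE)^d$ does not depend on $s$. Hence $H^{d-1}E=H^{d-2}E^2=0$, and $E=0$ by the Hodge index theorem \cite[Theorem~9.6.3]{Kl}. The conjugates of the $r_i$ therefore form a finite set. It is stable under conjugation, so no element occurs twice in a shortest product of its elements. It follows that $W$ is finite.

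Set $a_{ij}=\alpha_i\cdot\Gamma_j$, and let $i\neq j$. The ruled surface $\Gamma_j\times_{X_i}X$ has a tautological section, whose self-intersection has the sign of $a_{ij}$. The pull-back of an ample class of $X_j$ to this surface is nef, nonzero and orthogonal to the section. By the Hodge index theorem, $a_{ij}\leq 0$.

For a $W$-invariant scalar product we have $D\cdot\Gamma_i=2(D,\alpha_i)/(\alpha_i,\alpha_i)$. So the $\alpha_i$ lie in the half-space $(H,\cdot)>0$ and have pairwise nonpositive products. They are thus independent, and the same follows for the $\Gamma_i$. The number $a_{ij}a_{ji}\in[0,4)$ is rational, and it is an algebraic integer because $r_ir_j$ has finite order. Hence it equals $0,1,2$ or $3$, and the $r_i$ are the simple reflections of a finite Weyl group.

If $a_{ij}\neq 0$, then one of $a_{ij},a_{ji}\in\Z[1/p]$ is of the form $-p^e$. Twisting either of the two models we can make it $-1$, and the other one becomes an integer. The Coxeter graph has no cycles, so this can be done for all its edges at once.
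\end{proof}

We fix such models. Let $G$ be the adjoint group with Cartan matrix $(\alpha_i\cdot\Gamma_j)$, and $F=G/B$ its complete flag variety. The perfect variety $F^\pf$, with its $n$ elementary contractions, is the {\it homogeneous model} of $X$. We denote by $w_0$ the longest element of $W$, and by $N$ its length. An isomorphism $X\to F^\pf$ will be called {\it M\"obius} if, for every $i$, it takes the fibers of $\pi_i$ to the fibers of the $i$-th contraction by M\"obius maps.

\section{Bott--Samelson varieties and buildings}\label{sec:BS}

\subsection{Galleries}

We regard $X(k)$ as a chamber system, whose $i$-panels are the fibers of $\pi_i$. A {\it gallery} of type $\ell=(l_1,\dots,l_r)$ is a sequence of points $(x_0,\dots,x_r)$ with $\pi_{l_t}(x_{t-1})=\pi_{l_t}(x_t)$ for all $t$. It is {\it strict} if $x_{t-1}\neq x_t$ for all $t$.

The galleries of type $\ell$ starting at $x$ are the points of the Bott--Samelson variety $Z_\ell=Z_\ell(x)$, and their end points define a morphism $f_\ell:Z_\ell\to X$. If $\ell'$ is obtained by deleting the last letter of $\ell$, then
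$$Z_\ell=Z_{\ell'}\times_{X_{l_r}}X.$$
So $Z_\ell$ is the perfection of a tower of $\P^1$-bundles; in particular it is normal and simply connected. The equation $x_{t-1}=x_t$ defines a section of the $t$-th bundle, whose pull-back to $Z_\ell$ is a divisor $D_t$. The strict galleries form the complement $Z_\ell^\circ$ of these divisors. It is an iterated bundle of affine lines, hence affine.

The next formula is classical for flag varieties \cite{De2}.

\begin{lemma}\label{lem:isolated}
For every $L\in N^1(X)$ we have
\begin{equation}\label{eq:chev}
f_\ell^*L=\sum_{t=1}^r\big((r_{l_{t+1}}\cdots r_{l_r}L)\cdot\Gamma_{l_t}\big)D_t.
\end{equation}
If $\ell$ is a reduced word, every point of $Z_\ell^\circ$ is isolated in its fiber of $f_\ell$. If it is not, then $\dim f_\ell(Z_\ell)<r$.
\end{lemma}

\begin{proof}
The class $f_\ell^*L-(L\cdot\Gamma_{l_r})D_r$ is pulled back from $Z_{\ell'}$. The normal bundle of $D_r\simeq Z_{\ell'}$ is $f_{\ell'}^*\alpha_{l_r}$, so this class is the pull-back of $f_{\ell'}^*(r_{l_r}L)$. Formula (\ref{eq:chev}) follows by induction.

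If $\ell$ is reduced, the coefficients in (\ref{eq:chev}) are values of positive coroots on $L$, so they are positive for $L$ ample. A contracted curve meeting $Z_\ell^\circ$ would then be disjoint from every $D_t$. This is impossible, since $Z_\ell^\circ$ is affine.

Finally, $\int_{Z_\ell}L^r=\partial_{l_1}\cdots\partial_{l_r}(L^r)$ by Lemma \ref{lem:push}, and the operator $\partial_{l_1}\cdots\partial_{l_r}$ is zero when $\ell$ is not reduced \cite{De1}.
\end{proof}

We say that $X$ is {\it chain connected} if any two points are joined by a gallery.

\begin{corollary}\label{cor:connected}
Let $\ell$ be a reduced word for $w_0$.
\begin{enumerate}
\item The points joined to $x$ by a gallery form the closed irreducible set $f_\ell(Z_\ell(x))$, of dimension $N$.
\item If $X$ is chain connected, it is normal.
\item If $\dim N^1(X)=n$, then $X$ is chain connected.
\end{enumerate}
\end{corollary}

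\begin{proof}
For every $i$ the word $\ell i$ is not reduced. The image of $f_{\ell i}$ is thus irreducible of dimension at most $N$, so it equals the image of $f_\ell$. This proves (1). For (2), note that the normal locus is a nonempty union of fibers of each $\pi_i$.

For (3), take $H$ ample and set $E=\partial_{l_1}\cdots\partial_{l_N}(H^{N+1})\in N^1(X)$. Then $E\cdot\Gamma_i=\partial_iE=0$ for all $i$, hence $E=0$. Let $C$ be an irreducible curve through $x$. By Lemma \ref{lem:push}, the degree of $H^{N+1}$ on the variety of galleries of type $\ell$ starting on $C$ is $E\cdot C=0$. The end points of these galleries therefore form an irreducible set of dimension at most $N$, which must be $f_\ell(Z_\ell(x))$. So this set contains every such curve $C$, and it equals $X$.
\end{proof}

In view of (3), we assume from now on that $X$ is chain connected.

\subsection{The universal cover}

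Given $x\in X$ and a reduced word $\ell$ for $w_0$, let $\widetilde X_\ell(x)$ be the normalization of $X$ in the function field of $Z_\ell(x)$. We say that it {\it descends along} $\pi_i$ if it is isomorphic over $X$ to $Y\times_{X_i}X$, with $Y$ finite over $X_i$. This holds when $i$ is the last letter of $\ell$: take for $Y$ the normalization of $X_i$ in the function field of $Z_{\ell'}(x)$.

\begin{lemma}\label{lem:cover}
Assume that every $\widetilde X_\ell(x)$ descends along every $\pi_i$. Then they are all isomorphic to the universal \'etale cover $\widetilde X$ of $X$. Moreover:
\begin{enumerate}
\item $\widetilde X$ is chain connected by $n$ $\P^1$-fibrations, with the same Cartan matrix as $X$. Its maps $f_\ell$ are birational, for all base points and all reduced words $\ell$ for $w_0$.
\item If $\widetilde X\simeq F^\pf$, then $\widetilde X=X$.
\end{enumerate}
\end{lemma}

\begin{proof}
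The points over which $\widetilde X_\ell(x)\to X$ is not \'etale form a proper subset of $X$, by (P3). This subset is a union of fibers of each $\pi_i$, so it is empty. The normal variety $\widetilde X_\ell(x)$ is a birational image of $Z_\ell(x)$, so it is simply connected. Thus it is the universal cover.

The projections $\widetilde X\to Y$ are base changes of the $\pi_i$, and we give them the induced models. Galleries lift uniquely, so $\widetilde X$ and $X$ have the same Bott--Samelson varieties. The lift $Z_\ell(x)\to\widetilde X$ of $f_\ell$ has degree one, since $f_\ell$ and $\widetilde X\to X$ have the same degree. This gives (1).

In the situation of (2), a deck transformation fixes the $\alpha_i$, hence it acts trivially on $N^1(F)$. The rational Chow ring of $F\times F$ is generated by divisors. So the graph of the transformation is numerically a positive multiple of the diagonal, whose self-intersection is $|W|$. The transformation has therefore a fixed point, and it is the identity.
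\end{proof}

\begin{lemma}\label{lem:building}
Assume that the following hold for every base point $x$:
\begin{itemize}
\item[(a)] for every $w\in W$, the set $C_w(x)=f_\ell(Z_\ell^\circ(x))$ does not depend on the reduced word $\ell$ for $w$;
\item[(b)] $f_\ell$ is birational for every reduced word $\ell$ for $w_0$.
\end{itemize}
Then $X(k)$ is a building of type $W$, with Weyl distance $\delta(x,y)=w$ for $y\in C_w(x)$.
\end{lemma}

\begin{proof}
By the definition of a building \cite[Chapter~3]{Ro2}, we must show that the sets $C_w=C_w(x)$ partition $X$. Let $y\in C_w$, and let $y'\neq y$ lie in the $i$-panel of $y$. If $wr_i$ is longer than $w$, then $y'\in C_{wr_i}$. Otherwise we use a word for $w$ ending in $i$, and find $y'\in C_w\cup C_{wr_i}$. In particular the $C_w$ cover $X$.

Let $\ell$ be a reduced word for $w_0$. By (b) the fibers of $f_\ell$ are connected, so Lemma \ref{lem:isolated} shows that
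\begin{equation}\label{eq:cell}
f_\ell\mbox{ maps $Z_\ell^\circ$ isomorphically onto the complement of }f_\ell(D_1\cup\dots\cup D_N).
\end{equation}
Every reduced word extends to one for $w_0$, so $C_{w_0}$ meets no other $C_w$.

Suppose now that $y\in C_u\cap C_v$ with $u\neq v$, and take the length of $u$ maximal among all such pairs. Then $u\neq w_0$, so some $ur_i$ is longer than $u$. A point $y'\neq y$ of the $i$-panel of $y$ lies in $C_{ur_i}$, and also in $C_v$ or $C_{vr_i}$. Both $v$ and $vr_i$ differ from $ur_i$, which contradicts the maximality.
\end{proof}

Note that (\ref{eq:cell}) uses only hypothesis (b).

\subsection{Isomorphisms of buildings}

Assume (a) and (b). Two chambers are opposite if their distance is $w_0$. The non-opposite pairs are those joined by a gallery of length less than $N$, so they form a closed subset of $X\times X$. If $R,R'$ are opposite panels, each chamber of $R$ is non-opposite to exactly one chamber of $R'$. The resulting bijection $R\to R'$, called a {\it perspectivity}, is an isomorphism by (P2).

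\begin{remark}\label{rem:coord}
Let $\ell$ be a reduced word for $w\neq 1$, with last letter $i$. Choose $z$ with $\delta(z,x)=w_0w^{-1}$, so that $z$ is opposite to every chamber of $C_w(x)$. Let $R$ be the panel of $z$ whose type is opposite to $i$. It is opposite to the $i$-panel of every chamber of $C_{wr_i}(x)$. By (P2), the perspectivities give isomorphisms
$$Z^\circ_{\ell'}\times_{X_i}X\simeq Z^\circ_{\ell'}\times R,\qquad Z^\circ_\ell\simeq Z^\circ_{\ell'}\times(R\setminus\{z\}).$$
\end{remark}

\begin{lemma}\label{lem:algebraic}
Assume {\rm (a)} and {\rm (b)}. Let $\theta:X(k)\to F(k)$ be a type preserving isomorphism of buildings, which is M\"obius on the $n$ panels through some chamber. Then $\theta$ is a M\"obius isomorphism $X\to F^\pf$.
\end{lemma}

\begin{proof}
Opposition is an open condition and $X$ is irreducible, so any two panels of the same type have a common opposite panel. Since $\theta$ commutes with perspectivities, it is an isomorphism of perfect curves on every panel. By Remark \ref{rem:coord} and induction, it induces an isomorphism $Z^\circ_\ell(x)\to Z^\circ_\ell(\theta(x))$ for every reduced word $\ell$. By (\ref{eq:cell}), it is then an isomorphism on each of the open sets $C_{w_0}(x)$, and these cover $X$. Finally, the exponent of $\theta$ on the $i$-panels is constant, hence zero.
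\end{proof}

\section{Homogeneity in rank two}\label{sec:two}

In this section $n=2$, and $m=N\in\{2,3,4,6\}$ is the order of $r_1r_2$.

\subsection{Absence of ramification}

We use two elementary moves on galleries: deleting a step with equal end points, and merging two consecutive steps of the same type. Every gallery is taken by these moves to a unique strict gallery of alternating type, its {\it reduction}. This is the normal form theorem for the free product of two equivalence relations.

\begin{proposition}\label{prop:descent}
Every $\widetilde X_\ell(x)$ descends along both $\pi_1$ and $\pi_2$.
\end{proposition}

\begin{proof}
We may assume that $\ell$ ends in $1$, so that only $\pi_2$ has to be considered. Write $Z=Z_\ell(x)$ and $f=f_\ell$. Let $Z\to Y\to X_2$ be the Stein factorization of $\pi_2\circ f$, and consider the induced map
$$g:Z\longrightarrow P:=Y\times_{X_2}X.$$
The variety $P$ is normal and finite over $X$, so it suffices to prove that $g$ is birational.

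The map $Z_{\ell'}\to X_1$ is surjective and generically finite. Choose a strict gallery $z'=(x_0,\dots,x_{m-1})$ at which it is \'etale. By base change, $f$ is \'etale at $z=(x_0,\dots,x_{m-1},x_{m-1})$. We claim that $g^{-1}(g(z))=\{z\}$.

Let $\Phi$ be the connected component through $z$ of the fiber of $\pi_2\circ f$. Apply (\ref{eq:chev}) to the pull-back $L$ of an ample class of $X_2$. The coefficients are the values on $L$ of the $m$ positive coroots. The only one that vanishes is $\Gamma_2$, which occurs for $t=1$. Hence $D_2\cup\dots\cup D_m$ supports an effective divisor which is numerically trivial on $\Phi$. This divisor contains $z$, so it contains $\Phi$. In particular, every gallery in $\Phi$ has a reduction of length at most $m-1$.

For $u\in\Phi$, let $b(u)$ be the reduction of $u$, with its last step removed if that step has type $2$. We show that $b$ is constant on $\Phi$.

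First, $b$ takes finitely many values. Indeed, $b(u)$ is a strict gallery ending in the $2$-panel of $x_{m-1}$, and its type $\mu$ is such that the word $\mu2$ is reduced. If there were infinitely many such galleries of type $\mu$, a surface in $Z^\circ_{\mu2}$ would be mapped to that panel, contrary to Lemma \ref{lem:isolated}.

Second, the level sets of $b$ are closed. We have $b(u)=\gamma$ if and only if some sequence of moves takes $u$ to $\gamma$, or to $\gamma$ followed by a possibly trivial step of type $2$. There are finitely many sequences of moves, and each of them imposes only equalities on the entries of $u$.

Since $\Phi$ is connected, $b(u)=b(z)=(x_0,\dots,x_{m-2})$ for every $u\in\Phi$. Now suppose $g(u)=g(z)$. Then $u\in\Phi$ and $u$ ends at $x_{m-1}\neq x_{m-2}$, so the reduction of $u$ is $z'$. It is obtained from $u$ by a single move. As $\ell$ is alternating, this move deletes the last step. Hence $u=z$, and the claim is proved.

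Since $f$ is \'etale at $z$, the fiber product $Z\times_PZ$ coincides with the diagonal near $(z,z)$. By the claim, this is its only point over $g(z)$. By properness, $g$ is injective over a neighborhood of $g(z)$, and so it is birational by (P3).
\end{proof}

\begin{corollary}\label{cor:polygon}
The universal cover $\widetilde X$ satisfies the hypotheses of Lemma \ref{lem:building}.
\end{corollary}

\begin{proof}
Hypothesis (b) holds by Lemma \ref{lem:cover}. In (a) only $w_0$ has to be considered. By (\ref{eq:cell}), for either of its two words, the image of $Z^\circ_\ell$ is the set of points that cannot be reached from $x$ by a gallery of length $m-1$.
\end{proof}

\subsection{Traces}

Let $x$ be a point of a generalized polygon, and let $x^\perp$ be the union of the lines through $x$. If $y$ is a vertex opposite to $x$, that is, at distance $m$, its {\it trace} $x^y$ is the set of points of $x^\perp$ at distance $m-2$ from $y$. It consists of one point, different from $x$, on each line through $x$. The point $x$ is called {\it projective} if $x^\perp$, with the lines through $x$ and the traces as its lines, is a projective plane.

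In ${\rm W}(K)\subset\P^3(K)$ and ${\rm H}(K)\subset\P^6(K)$ every $x^\perp$ is a linear plane, and the traces are its lines not containing $x$. The converse is due to Schroth \cite{Sc} for quadrangles and to Ronan \cite{Ro1} for hexagons; see \cite[Sections~6.2 and~6.3]{VM}.

\begin{theorem}\label{thm:SR}
A thick generalized quadrangle (respectively, hexagon) all of whose points are projective is isomorphic to ${\rm W}(K)$ (respectively, ${\rm H}(K)$) for some field $K$.
\end{theorem}

In the next statement $X$ satisfies (a) and (b), and $m\geq 3$. We number the fibrations so that $\alpha_1\cdot\Gamma_2=-1$. We view $X$ as the set of flags of an $m$-gon, with points $X_2$ and lines $X_1$.

\begin{proposition}\label{prop:projective}
Every point $x$ is projective. More precisely, there is a collineation $x^\perp\simeq\P^2(k)$ which is M\"obius on the pencil of lines through $x$ and on each of these lines.
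\end{proposition}

\begin{proof}
Let $\Lambda=\pi_2^{-1}(x)$ be the pencil, and let $S=\Lambda\times_{X_1}X$. The tautological section of $S\to\Lambda$ has normal bundle $\cO(-1)$. Its complement, whose points are those of $x^\perp\setminus\{x\}$, is therefore a torsor under $\cO(1)$. A trace $x^y$ is closed in $S$, so by (P2) it is a section $s_y$ of this torsor.

The differences $s_y-s_{y'}$ belong to $H^0(\Lambda,\cO(1))$. This is the space of binary forms of degree one with nonnegative exponents in $\Z[1/p]$. We claim that these differences are ordinary linear forms.

Suppose first that $y\neq y'$ have a common neighbor $c$. Then $c$ is at distance $m-1$ from $x$, and we let $x,L_0,z_0,\dots$ be the shortest path from $x$ to $c$. The point $z_0$ lies on both traces. Any line $L\neq L_0$ through $x$ is opposite to $c$, so $\pr_L$ is injective on the neighbors of $c$, and the two traces differ on $L$. Thus $s_y-s_{y'}$ has exactly one zero. For $q$ a large power of $p$, its $q$-th power is an ordinary form of degree $q$ with one zero, hence the $q$-th power of a linear form. This proves the claim in this case.

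In general, let $U\subset X$ be the open set of flags containing a vertex opposite to $x$. It is enough to join any two flags of $U$ by a gallery contained in $U$. Fix $u\in U$ and a reduced word $\ell$ for $w_0$. The galleries contained in $U$ form an open subset of $Z_\ell(u)$, which is nonempty because it contains the constant gallery. So their end points fill a dense open subset of $X$. The open sets obtained from two choices of $u$ meet, and the claim follows.

Taking one trace as the zero section, we identify $x^\perp\setminus\{x\}$ with the total space of $\cO(1)$, that is, with the complement of a point in $\P^2(k)$. By the claim, every trace is a line missing that point. All such lines occur. Indeed, given points $z_1,z_2\neq x$ on different lines through $x$, the path joining them through $x$ lies in an apartment, and the vertex of that apartment opposite to $x$ has a trace containing $z_1$ and $z_2$.
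\end{proof}

\begin{corollary}\label{cor:two}
If $n=2$, every chain connected $X$ admits a M\"obius isomorphism to its homogeneous model.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:cover}\,(2) and Corollary \ref{cor:polygon}, we may replace $X$ by $\widetilde X$ and assume (a) and (b). If $m=2$, the building is the product of two panels, and Lemma \ref{lem:algebraic} applies.

Let $m\geq 3$. There is an isomorphism $\theta$ from our polygon to $\P^2(K)$, ${\rm W}(K)$ or ${\rm H}(K)$, for some field $K$. For $m=3$ this is Proposition \ref{prop:projective}, and otherwise it follows from Theorem \ref{thm:SR}. The restriction of $\theta$ to a plane $x^\perp$ is a collineation $\P^2(k)\to\P^2(K)$, so it is semilinear with respect to an isomorphism $k\simeq K$. Identifying the two fields through it, we make the restriction linear.

The target is then the building $F(k)$, with the right numbering: the lines through a point fill a plane, so $\alpha_1\cdot\Gamma_2=-1$ there too. Moreover $\theta$ is M\"obius on the two panels of a flag containing $x$. We conclude by Lemma \ref{lem:algebraic}.
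\end{proof}

\section{Homogeneity in arbitrary rank}\label{sec:general}

\subsection{Extension from the residues}\label{ssec:ext}

For $i\neq j$, let $R_{ij}(x)$ be the set of points joined to $x$ by galleries in the letters $i,j$. By Corollary \ref{cor:connected}, applied to $\pi_i$ and $\pi_j$, it is a projective perfect variety, chain connected by two $\P^1$-fibrations. By Corollary \ref{cor:two} it is a perfect flag variety of rank two.

\begin{proposition}\label{prop:building}
The hypothesis of Lemma \ref{lem:cover} holds, and $\widetilde X$ satisfies the hypotheses of Lemma \ref{lem:building}.
\end{proposition}

\begin{proof}
Any two reduced words for the same element are related by braid moves. Suppose that $\ell_1$ and $\ell_2$ differ by one braid move in the letters $i,j$. The residues $R_{ij}$ are buildings, so the corresponding segment of a strict gallery of type $\ell_1$ can be replaced, in a unique way, by a strict segment of the other type with the same end points. This gives a bijection $Z^\circ_{\ell_1}\to Z^\circ_{\ell_2}$ over $X$, and proves (a).

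The graph of this bijection is closed, being defined by the equality of the remaining entries. So the bijection is birational by (P3), and $\widetilde X_\ell(x)$ does not depend on $\ell$. Every $i$ is the last letter of some reduced word for $w_0$, hence $\widetilde X_\ell(x)$ descends along every $\pi_i$. Lemma \ref{lem:cover} now gives (b) for $\widetilde X$, and the argument above, applied to $\widetilde X$, gives (a).
\end{proof}

Denote by $E_2(c)$ the union of the residues of rank two through a chamber $c$. Tits' extension theorem \cite[Theorem~4.1.2]{Ti} reads as follows: given two thick buildings of the same irreducible spherical type, of rank at least three, every bijection $E_2(c)\to E_2(c')$ that sends $c$ to $c'$, and preserves $i$-adjacency in both directions for all $i$, extends to an isomorphism.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We pass to the perfection, which is chain connected by Corollary \ref{cor:connected}, and construct a M\"obius isomorphism $X\to F^\pf$. We may assume $n\geq 2$. By Proposition \ref{prop:building} and Lemma \ref{lem:cover}\,(2), we may also assume that $X$ satisfies (a) and (b).

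Fix chambers $c\in X$ and $c'\in F$. For each $i$, choose a M\"obius map $\theta_i$ between their $i$-panels, sending $c$ to $c'$. Corollary \ref{cor:two} provides M\"obius isomorphisms $\theta_{ij}:R_{ij}(c)\to R_{ij}(c')$. The adjoint group of $R_{ij}(c')$ is transitive on it. The stabilizer of $c'$ induces, on the two panels through $c'$, every pair of M\"obius transformations fixing $c'$: use the maximal torus and the two simple root subgroups. So we may arrange that $\theta_{ij}$ extends both $\theta_i$ and $\theta_j$.

Two distinct residues of rank two through $c$ meet in a panel through $c$, or only in $c$. Hence the $\theta_{ij}$ glue to a bijection $E_2(c)\to E_2(c')$. Two distinct adjacent chambers of $E_2(c)$ lie in a common residue $R_{ij}(c)$, namely any one containing the chamber that is farther from $c$. The same holds in $F$, so our bijection preserves adjacency in both directions.

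A building is the product of its residues through $c$ corresponding to the connected components of the diagram \cite[Theorem~3.10]{Ro2}. Applying Tits' theorem to the factors of rank at least three, we obtain an isomorphism of buildings that extends the $\theta_i$. It is a M\"obius isomorphism by Lemma \ref{lem:algebraic}.

By (P1), its inverse descends to a finite bijective morphism from a Frobenius twist of $F$ to the given variety. This twist is isomorphic to $F$, since $F$ is defined over the prime field.
\end{proof}

\subsection{Smooth fibrations}

For separable polygons we need the following complement, which is a case of the results of \cite{GSB}. We include a short deduction; the argument with the Euler characteristic comes from \cite[Section~2]{OSWW}.

\begin{proposition}\label{prop:smooth}
If the morphisms $\pi_i$ in Theorem \ref{thm:main} are smooth, then $X\simeq G/B$.
\end{proposition}

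\begin{proof}
Here we work with varieties of finite type. The given fibrations are models, and the numbers $\alpha_i\cdot\Gamma_j$ are integers, so no twist is needed in Proposition \ref{prop:cartan}. We thus have a M\"obius isomorphism $\theta:X^\pf\to F^\pf$. The smooth locus of $X$ is a union of fibers of each $\pi_i$, so $X$ and the $X_i$ are smooth.

We first show that $f_\ell$ has degree one, inseparable degree included, when $\ell$ is a reduced word for $w_0$. Set $A=-K_X/2$, write ${\rm td}(X)=e^A\hat A(X)$, and let $h(D)=\int_Xe^D\hat A(X)$. The class $\hat A(X)$ is the product of $\pi_i^*\hat A(X_i)$ and a power series in $\alpha_i^2$. As in Lemma \ref{lem:push}, this gives $h(r_iD)=-h(D)$. So $h$ vanishes on $N=\dim X$ distinct hyperplanes, and it is equal to its leading term $D^N/N!$. By Riemann--Roch, $\chi(\cO_X)=h(A)=A^N/N!$. Therefore
$$N!\,\chi(\cO_X)\deg f_\ell=\int_{Z_\ell}A^N=\partial_{l_1}\cdots\partial_{l_N}(A^N).$$
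Since $A\cdot\Gamma_i=1$ for all $i$, the right hand side depends only on the Cartan matrix. Computing it on $F$ we find $N!$, and so $\deg f_\ell=1$.

Two facts follow. First, $Z_\ell^\circ\to X$ is an open immersion. Second, taking $\ell$ to end in $i$, the divisor $f_{\ell'}(Z_{\ell'}(z))$ is birational to $X_i$ for every $z$, so it has degree one on $\Gamma_i$.

Now let $\ell$ be any reduced word ending in $i$, and let $R$ be as in Remark \ref{rem:coord}. The divisors just described, for three distinct chambers $z\in R$, cut out three disjoint sections of the $\P^1$-bundle $Z^\circ_{\ell'}\times_{X_i}X$. The same holds for $F$. The map $\theta$ respects these sections and is M\"obius on the fibers. By induction, it induces an isomorphism of varieties on each $Z^\circ_\ell$. Hence it is an isomorphism on each $C_{w_0}(x)$, and so on $X$.
\end{proof}

\section{Algebraic polygons}\label{sec:polygons}

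\begin{notation}
We fix an algebraic $m$-gon, with vertex set $\cV=\cP\sqcup\cL$ and set of flags $X\subset\cP\times\cL$. We denote by $d$ the distance, and by $\Pi(v)$ the set of neighbors of $v$. Unless stated otherwise, algebraic sets are replaced by their perfections, so that $\pr$ is a morphism.
\end{notation}

The set $X$ is constructible, being the image of $(a,b)\mapsto(a,\pr_a(b))$ for $a\in\cP$. Hence $d$ is a constructible function. If $v$ and $v'$ are opposite, then
$$\Pi(v)=\{a\,|\,d(a,v')=m-1,\ \pr_v(\pr_{v'}(a))=a\}.$$
So $\Pi(v)$ is locally closed, and $\pr_{v'}:\Pi(v)\to\Pi(v')$ is an isomorphism.

The compositions of such maps that return to $v$ form a $2$-transitive group on $\Pi(v)$ \cite[Lemma~1.5.1]{VM}. By transitivity, $\Pi(v)$ is locally the perfection of a smooth variety. By $2$-transitivity, and because it is infinite, it is connected. Thus it is irreducible, of positive dimension.

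\subsection{Point rows and pencils}

The map $\mu$ in the next proof is a form of the multiplication used in the coordinatization of polygons, cf. \cite[Chapter~3]{VM}.

\begin{proposition}\label{prop:rows}
Every $\Pi(v)$ is isomorphic to $(\P^1)^\pf$.
\end{proposition}

\begin{proof}
Consider an apartment, that is, a cycle $(v_j)$, $j\in\Z/2m$. Set
$$S=\Pi(v_{m-1})\setminus\{v_m\},\qquad T=\Pi(v_{-2})\setminus\{v_{-1}\}.$$
Every $s\in S$ is opposite to $v_{-2}$. If $s\neq v_{m-2}$, it is also opposite to $v_0$, and we obtain an isomorphism
$$\varphi_s=\pr_{v_0}\circ\pr_s:\Pi(v_{-2})\longrightarrow\Pi(v_0),\qquad \varphi_s(v_{-1})=v_{-1},\quad\varphi_s(v_{-3})=v_1.$$
If $s=v_{m-2}$ and $t\in T$, then $\pr_s(t)\neq v_{m-3}$. So this vertex is still at distance $m-1$ from $v_0$, and its image under $\pr_{v_0}$ is $v_1$. We have therefore a morphism
$$\mu:S\times T\longrightarrow\Pi(v_0),\qquad\mu(s,t)=\pr_{v_0}(\pr_s(t)),$$
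which satisfies
\begin{equation}\label{eq:axes}
\mu^{-1}(v_1)=(\{v_{m-2}\}\times T)\cup(S\times\{v_{-3}\}).
\end{equation}

Near the point $(v_{m-2},v_{-3})$, the set (\ref{eq:axes}) is defined by $\dim\Pi(v_0)=\dim T$ equations in a smooth variety of dimension $\dim S+\dim T$. Removing that point disconnects it. By Grothendieck's connectedness theorem \cite[XIII, Th\'eor\`eme~2.1]{SGA}, the quotient of a complete local domain of dimension $r$ by at most $r-2$ elements has connected punctured spectrum. Hence $\dim S=1$. Since $v_{m-1}$ was arbitrary, every $\Pi(v)$ is the perfection of a smooth connected curve.

Let $C$ be such a curve for $\Pi(v_{-2})$. By (\ref{eq:axes}), the map $\mu(\cdot,t)$ is nonconstant for $t\neq v_{-3}$, so there are infinitely many distinct $\varphi_s$. Each of them is an isomorphism of smooth curves composed with a power of Frobenius, possibly negative. They form an algebraic family, so by (P1) only finitely many powers occur. Comparing those with the same power, we find infinitely many automorphisms of $C$ fixing the two points $v_{-1}$ and $v_{-3}$.

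The completion of $C$ is then $\P^1$, and these automorphisms form an infinite subset of ${\mathbb G}_m$. They preserve the finite set $\P^1\setminus C$, which contains neither fixed point. So this set is empty. As $v_{-2}$ was arbitrary, the proof is complete.
\end{proof}

\subsection{The variety of flags}

\begin{lemma}\label{lem:proper}
The set $X$ is closed in $\cP\times\cL$, and proper over both factors.
\end{lemma}

\begin{proof}
Let $\overline\cL$ be a compactification of $\cL$. By symmetry, it suffices to show that $X$ is closed in $\cP\times\overline\cL$. As $X$ is constructible, we may argue with an irreducible curve $T$ and a morphism $(a,b):T\to\cP\times\overline\cL$ whose general value lies in $X$. We must show that its value at a given $t_0\in T$ lies in $X$ too.

For a vertex $v$, let $d_0(v)=d(v,a(t_0))$, and let $d_1(v)$ be the general value of $d(v,a(t))$. If $d_j(v)<m$, then $d_j$ increases by one at all the neighbors of $v$ except at most one. If $d_j(v)=m$, it takes the value $m-1$ at all of them. Moreover $d_0$ and $d_1$ have the same parity. Walking in the graph and avoiding the exceptional neighbors, we reach a vertex $v$ with $d_0(v)=d_1(v)=m$.

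Shrinking $T$ around $t_0$, we may assume that every $a(t)$ is opposite to $v$. The pairs $(t,L)$ with $L\in\Pi(a(t))$ then form the image of
$$T\times\Pi(v)\longrightarrow T\times\overline\cL,\qquad(t,z)\longmapsto(t,\pr_{a(t)}(z)).$$
This image is closed, because $\Pi(v)$ is complete. Hence it contains $(t_0,b(t_0))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polygons}]
By Lemma \ref{lem:proper}, the walks of a given length starting at $v$ form a complete algebraic set. Hence the set $U_v$ of vertices opposite to $v$ is open. Over $U_v$, the map $(a,z)\mapsto(a,\pr_a(z))$ identifies $U_v\times\Pi(v)$ with the corresponding set of flags; its inverse is given by $\pr_v$. So both projections of $X$ are Zariski locally trivial, with fiber $(\P^1)^\pf$.

Every flag is reached from a fixed one by a gallery of a given alternating type of length $m$. These galleries form a tower of bundles with fiber $(\P^1)^\pf$. It follows that $X$, $\cP$ and $\cL$ are irreducible and complete. By Lemma \ref{lem:loctriv} the two projections are $\P^1$-fibrations. As in Corollary \ref{cor:connected}\,(2), the three perfect varieties are normal.

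Let us check that they are projective. Fix a neighbor $v_1$ of $v$. The walks $(v,v_1,\dots,v_m)$ with $v_m\in U_v$ are exactly those without backtracking. They form an iterated bundle of affine lines, which maps properly and bijectively onto $U_v$. So $U_v$ is affine, by (P2). By irreducibility, finitely many points, or finitely many lines, have a common opposite vertex, and hence lie in an affine open set. A normal variety with this property is quasi-projective \cite{Be}. Applying this to the normalizations of the given varieties, we find that $\cP$ and $\cL$ are projective, and so is $X$.

Theorem \ref{thm:main} now identifies $X$, together with its two fibrations, with the perfection of $G/B$, where $G$ has rank two. The polygon is therefore the building of $G$, and $G$ is simple because $m\geq 3$. The induced bijections on points and on lines have closed graphs, so they are isomorphisms by (P2).

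Suppose finally that the polygon is separable, and go back to the given algebraic sets. Each $\Pi(v)$ has a transitive group of automorphisms, so it is smooth, and hence isomorphic to $\P^1$. The trivializations above are isomorphisms of varieties. Thus the two projections of $X$ are smooth, and so are $X$, $\cP$ and $\cL$. Proposition \ref{prop:smooth} gives $X\simeq G/B$, and this isomorphism descends to the two contractions.
\end{proof}

\section{Consequences for buildings and conic bundles}\label{sec:cons}

For complete varieties no assumption on the geometric operations is necessary.

\begin{corollary}\label{cor:complete}
Let a generalized polygon, in which every vertex has infinitely many neighbors, have complete algebraic sets of points and lines, and a closed set of flags. Then it is isomorphic, up to duality, to $\P^2(k)$, ${\rm W}(k)$ or ${\rm H}(k)$.
\end{corollary}

\begin{proof}
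The pairs joined by a walk of given length form a closed set. So the pairs at distance $m-1$ form an open set, on which $\pr$ has closed graph. By (P2) the polygon is algebraic.
\end{proof}

\begin{corollary}
Let $\pi_i:X\to X_i$ be surjective morphisms of projective varieties whose fibers are infinite, and are the panels of a spherical building structure on $X(k)$ with no factor of rank one. Then $X$ is universally homeomorphic to a complete flag variety $G/B$, and the building is that of $G$.
\end{corollary}

\begin{proof}
Every panel lies in an irreducible residue of rank two. This residue is closed, and it is a polygon as in Corollary \ref{cor:complete}. So the perfection of every panel is $(\P^1)^\pf$.

Fix a chamber $z$, and let $R$ be its panel of type opposite to $i$. The chambers whose distance from $z$ is neither $w_0$ nor $w_0r_i$ form a closed set, since it is a finite union of images of spaces of galleries. Its image in $X_i$ is the complement of the set $U$ of panels opposite to $R$. So $U$ is open and, by (P2), the perspectivities onto $R$ trivialize the perfection of $\pi_i$ over $U$. We conclude by Lemma \ref{lem:loctriv} and Theorem \ref{thm:main}.
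\end{proof}

A conic bundle is called {\it wild} if all its fibers are double lines. Between smooth varieties this happens only for $p=2$. Fano threefolds with such a structure were classified by Mori and Saito \cite{MS}.

\begin{corollary}
Let $p=2$, and let $X$ be a smooth projective variety of Picard number $n$. Assume that $X$ has $n$ distinct conic bundle structures over projective varieties, each of them smooth or wild. Then $X$ is universally homeomorphic to a complete flag variety.
\end{corollary}

\begin{proof}
A wild conic bundle is given locally on the base by an equation $ax^2+by^2+cz^2=0$. Over the perfection of the base, this is the square of a nowhere vanishing linear form. The corresponding bundle of lines is a model, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:example}
The variety in Theorem \ref{thm:main} may fail to be homogeneous, even when it is a smooth Fano variety. For $p=2$, let $X\subset\P^2\times\P^2$ be defined by
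$$ax^2+by^2+c(z^2+xy)=0.$$
It is the pull-back of the variety of flags of $\P^2$ under the bijective morphism $(x:y:z)\mapsto(x^2:y^2:z^2+xy)$. Hence it is smooth, and both projections are $\P^1$-fibrations up to Frobenius. But the fiber over $(a:b:c)$ is a smooth conic for $c\neq 0$, and a double line for $c=0$.
\end{remark}

\end{document}
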